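\documentclass[reqno,12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,array}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Nodal curves on a K3 surface]{On the Kodaira dimension of the spaces of nodal curves on a K3 surface}
\author{Claude}
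\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(S,L)$ be a general primitively polarized K3 surface of genus $p$. We determine the Kodaira dimension of the Severi variety of $\delta$-nodal curves in $|L|$, for all $p$ and all $\delta\leq p-4$. It is uniruled if $3\delta<p$, birational to the Hilbert scheme $S^{[\delta]}$ if $3\delta=p$, and of general type if $3\delta>p$. For the three remaining values of $\delta<p$, the same holds for at least one irreducible component. The first two cases come from interpolation. The third is the main result, and is proved by running a minimal model program on an explicit degeneration. For $p\geq63$ and $\delta\le p-4$ we deduce the Kodaira dimension of the moduli space of $\delta$-nodal curves on K3 surfaces of genus $p$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the birational type of the \emph{Severi variety}
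\[
V_\delta(S,L)=\{C\in|L| : C \text{ is integral, with $\delta$ nodes as its only singularities}\}.
\]
Here $S$ is a complex K3 surface and $L$ is a primitive ample line bundle with $L^2=2p-2$, so that $|L|=\PP^p$. The curves in $V_\delta(S,L)$ have geometric genus $g:=p-\delta$, and we always assume $g\geq1$. For general $(S,L)$ the Severi variety is non-empty and smooth of pure dimension $g$, see \cite{Ch1,DS}. Letting $(S,L)$ vary in its $19$-dimensional moduli space $\cF_p$, one obtains the moduli space $\cV_{p,\delta}$ of triples $(S,L,C)$.

The classical way to parametrize nodal curves is to choose the nodes first. Severi used it in the plane to show that $\mathcal M_g$ is unirational for $g\leq10$, see \cite{AC}. In our setting it amounts to studying the right-hand map in the diagram
\[
\mathcal N_{g,\delta}\ \longleftarrow\ V_\delta(S,L)\ \longrightarrow\ S^{[\delta]},
\]
which sends a curve to its set of nodes. The left-hand map goes to the moduli space of abstract $\delta$-nodal curves of geometric genus $g$. A node at a given point imposes three linear conditions, so the method can work only for $3\delta\leq p$. We ask what happens beyond this bound, when the nodes are forced into special position.

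For abstract curves such questions have a long history. The space $\overline{\mathcal M}_g$ is of general type for $g\geq24$ by \cite{HM,EH}; see \cite{Fa,FV} for recent progress in lower genus. Schwarz \cite{Sch} proved that $\overline{\mathcal N}_{g,\delta}$ is of general type for $g\geq24$, and for $5\leq g\leq23$ when $\delta$ lies between two explicit bounds. She asked whether the upper bound is necessary.

On K3 surfaces, most work on Severi varieties has dealt with non-emptiness, degrees, moduli maps and irreducibility. After partial results such as \cite{CD}, Bruno and Lelli-Chiesa \cite{BLC} proved that $V_\delta(S,L)$ is irreducible for general $(S,L)$ and $\delta\leq p-4$. For $g=1$, Chen, Greer and Yang \cite{CGY} gave a lower bound for the sum of the genera of the components. We know of no earlier determination of the Kodaira dimension for $g\geq2$ and $3\delta>p$.

Our main result says that the Severi variety is of general type as soon as the classical parametrization fails.

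\begin{theorem}\label{main}
Let $(S,L)$ be a general primitively polarized K3 surface of genus $p\geq2$, and let $0\leq\delta\leq p-1$. Then $V_\delta(S,L)$ has an irreducible component $V$ as in the following table:
\[
\begin{array}{c|c|c|c}
 & 3\delta<p & 3\delta=p & 3\delta>p\\ \hline
\text{birational type of }V & S^{[\delta]}\times\PP^{p-3\delta} & S^{[\delta]} & \text{general type}\\
\kappa(V) & -\infty & 0 & p-\delta
\end{array}
\]
If $\delta\leq p-4$, then $V=V_\delta(S,L)$.
\end{theorem}

The last sentence is the theorem of \cite{BLC}, which is not used in the construction of $V$. When the surface varies we obtain:

\begin{theorem}\label{univ}
Let $p\geq63$ and $0\le\delta\leq p-4$. Then $\cV_{p,\delta}$ is uniruled if $3\delta<p$, has Kodaira dimension $19$ if $3\delta=p$, and is of general type if $3\delta>p$.
\end{theorem}

The condition $3\delta>p$ is equivalent to $\delta>g/2$. So in each geometric genus the lower bound on the number of nodes is sharp, and there is no upper bound.

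For the proof we specialize $S$ to an elliptic K3 surface $S_0$, as in the work of Bryan and Leung \cite{BL} and Chen \cite{Ch2}. A node can then degenerate in two ways. Either it tends to an arbitrary point of $S_0$ and uses up three elliptic fibres, or it tends to the curve $Y\subset S_0$ of points of order two and uses up two. Up to a further factor, which is a curve of genus at least two, the limit of the Severi variety therefore has a component $S_0^{[a]}\times\Sym^kY$. This component is not of general type when $a>0$. However, it meets a ruled component along a divisor $D$ which is big on the factor $S_0^{[a]}$, and the rulings meet $D$ in $k+1$ points. For $k\geq1$ this prevents a minimal model program from contracting them, and $D$ then supplies the missing positivity. The case $k=0$, with no further factor, is the borderline $3\delta=p$.

Several ingredients come from earlier work. The non-split normal bundle of an elliptic fibre and its blow-up are from \cite{Ch2}. The curves which appear on the exceptional divisor are the elliptic Calogero--Moser spectral curves, or tangential covers, of \cite{Kr,TV}, and the basis \eqref{gen} is essentially that of \cite{DP}. That a component of general type in a special fibre forces the general fibre to be of general type is known, see \cite{Ta}; Proposition \ref{crit} extends this statement. For the use of minimal models to compare volumes of fibres, see \cite{HMX}.

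Theorem \ref{main} says nothing about possible further components for $g\leq3$, or about the systems $|mL|$ with $m\geq2$. Our method needs a surface with moduli, so it does not apply to plane curves.

In Section \ref{s2} we deduce Theorem \ref{univ} from Theorem \ref{main}. Section \ref{s3} gives a sufficient condition for general type in terms of a degeneration. In Section \ref{s4} we expand the linear system near $S_0$. In Section \ref{s5} we compute the limit of the Severi variety, and settle the cases $3\delta-p\leq\min(3,g)$. The other cases need many nodes on a single elliptic fibre and are treated in Section \ref{s6}.

\section{Proof of Theorem \ref{univ}}\label{s2}

We assume Theorem \ref{main} and consider the projection $\cV_{p,\delta}\to\cF_p$. Its source is irreducible by \cite{BLC}. A general $(S,L)$ of genus $p\geq3$ has no non-trivial automorphisms, so the general fibre is $V_\delta(S,L)$. If $3\delta<p$, the fibre is uniruled, and so is the total space.

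For $p\geq63$ the base $\cF_p$ is of general type \cite{GHS}. Over a base of general type the Kodaira dimension is additive \cite{Vi}, so
\[
\kappa(\cV_{p,\delta})=19+\kappa(V_\delta(S,L)).
\]
This gives the other two cases. \qed

\section{A sufficient condition for general type}\label{s3}

We first record how components of the Severi variety will be recognized. An irreducible family of integral curves of geometric genus $h$ on a K3 surface has dimension at most $h$. If its dimension is $h\geq1$, the normalization of its general member is an immersion into the surface \cite[Section 4]{DS}.

\begin{lemma}\label{nodal}
Let $W\subset|L|$ be an irreducible subvariety of dimension $g=p-\delta\geq1$, whose general member is integral and has at least $\delta$ singular points. Then this member lies in $V_\delta(S,L)$, and $\overline W$ is the closure of a component of $V_\delta(S,L)$.
\end{lemma}

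\begin{proof}
The geometric genus is at most $g$, and hence equal to $g$ by the dimension bound. So there are exactly $\delta$ singular points, and each is a node or an ordinary cusp. An immersed curve has no cusps.
\end{proof}

The following criterion does not involve K3 surfaces.

\begin{proposition}\label{crit}
Let $\cX\to T$ be a surjective projective morphism from a normal variety to a smooth curve, and let $0\in T$. Let $X$ be a non-uniruled component of multiplicity one of the fibre $\cX_0$. Assume either that $X$ is of general type, or that there are a second component $X'$ of $\cX_0$ and a prime divisor $D$ of $X$, contained in $X'$, with the following properties.
\begin{enumerate}
\item[(i)] At the generic point of $D$, the variety $\cX$ is smooth and $\cX_0=X+X'$ has normal crossings.
\item[(ii)] On some smooth projective model $\bar X$ of $X$, the transform $\bar D$ of $D$ is a divisor, and $K_{\bar X}+\eta\bar D$ is big for all $\eta>0$.
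\item[(iii)] $X'$ is birational to $Z\times\PP^1$ with $Z$ not uniruled, and the induced map $D\dashrightarrow Z$ is dominant of degree at least two.
\end{enumerate}
Then the components of a very general fibre $\cX_t$ are of general type.
\end{proposition}

\begin{proof}
We treat the case where $D$ is given. After Stein factorization, resolution and shrinking $T$, we may assume that the fibres are connected, that $\cX$ is smooth, and that $\Delta=(\cX_0)_{\mathrm{red}}$ has simple normal crossings. None of this changes $\cX$ at the generic point of $D$. Let $g$ be the dimension of the fibres.

Choose a general effective ample $\Q$-divisor $A$ with small coefficients such that $K_\cX+\Delta+A$ is nef over $T$. For rational $0<\epsilon<1$ put $\Gamma=\Delta+\epsilon A$. The pair $(\cX,\Gamma)$ is dlt. Subtracting a small multiple of $\cX_0$ makes it klt and does not change its numerical class over $T$. By \cite[Corollary 1.4.2]{BCHM}, the $(K_\cX+\Gamma)$-minimal model program over $T$ with scaling of $A$ ends with a minimal model or a Mori fibre space. All pairs in the program are $\Q$-factorial and dlt. We use the same letters for birational transforms.

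\emph{Step 1. Every extremal contraction $\varphi$ of the program is an isomorphism at the generic point of $D$.}

Take the first $\varphi$ for which this fails. Then $D$ lies in a component $E$ of the exceptional locus, where $E=\cX$ if $\varphi$ is of fibre type. By \cite[Theorem 1]{Ka}, $E$ is covered by a family of rational curves contracted by $\varphi$. By specialization, every point of $E$ lies on such a curve contained in $E$. These curves lie in fibres over $T$.

If $E=\cX$ or $E=X$, it follows that $X$ is uniruled, contrary to assumption. If $E=D$, or if $E$ is a divisor dominating $T$, then $D$ is a component of $E\cap\cX_0$. So $D$ is uniruled, which is impossible because $D$ is generically finite over $Z$.

By (i), the only remaining case is $E=X'$. The variety $X'$ is normal, and adjunction gives
\[
(K_\cX+\Gamma)|_{X'}=K_{X'}+\Gamma',\qquad (X',\Gamma')\text{ dlt},\qquad \Gamma'\geq D.
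\]
Let $G$ be a general fibre of the Stein factorization of $\varphi|_{X'}$. It has positive dimension, the pair $(G,\Gamma'|_G)$ is dlt, and $-(K_G+\Gamma'|_G)$ is ample. Hence $G$ is rationally connected, by \cite[Proposition 2.43]{KM} and \cite{Zh}. As $Z$ is not uniruled, $G$ maps to a point of $Z$. So $G\cong\PP^1$ is a general fibre of $X'\dashrightarrow Z$, and it meets $D$ in at least two points. Then $\deg(K_G+\Gamma'|_G)\geq0$, a contradiction.

\emph{Step 2. A lower bound for the volume.}

By Step 1, the program ends with a model $\cX^\epsilon$ on which $N=K_{\cX^\epsilon}+\Gamma$ is nef over $T$. The component $X$ survives on it and is normal, and adjunction gives $N|_X=K_X+\Gamma_X$ with $\Gamma_X\geq D$.

Fix a rational $0<\eta\leq1$ so small that $(\bar X,\eta\bar D)$ is canonical. Put $v=\vol(K_{\bar X}+\eta\bar D)>0$; this number does not depend on $\epsilon$. For sufficiently divisible $l$, a section of $l(K_{\bar X}+\eta\bar D)$ is a rational $l$-canonical form whose only pole, on any normal model, lies along $D$ and has order at most $l\eta$. Therefore $\vol(N|_X)\geq v$.

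The steps of the program preserve the volume on a general fibre. Using that $N$ is nef, we get
\[
\vol(K_{\cX_t}+\epsilon A|_{\cX_t})=N^g\cdot\cX^\epsilon_t=N^g\cdot\cX^\epsilon_0\geq N^g\cdot X\geq v .
\]
For very general $t$ this holds for all rational $\epsilon\in(0,1)$. By continuity of the volume, $\vol(K_{\cX_t})\geq v$.

If $X$ is of general type, then no step contracts $X$ or is of fibre type, because $X$ is not uniruled. Step 2 then applies with $D=0$.
\end{proof}

\section{The linear system near an elliptic K3 surface}\label{s4}

For $p=2$ the surface $S$ is a double plane. Then $V_0$ is open in $\PP^2$ and $V_1$ is birational to the branch sextic, so Theorem \ref{main} holds. From now on $p\geq3$.

Let $\pi:S_0\to\PP^1$ be a very general elliptic K3 surface with a section $\Sigma$. It has $24$ nodal fibres, and $\Pic S_0$ is generated by $\Sigma$ and the fibre class $F$. In particular $\Sigma$ is the only section. The line bundle $L_0=\cO(\Sigma+pF)$ is a primitive polarization of genus $p$ with fixed part $\Sigma$. We identify its sections with polynomials $P(z)$ of degree at most $p$, where $z$ is an affine coordinate on the base.

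Let $B\subset\A^1$ be a dense open set over which $\pi$ is smooth. We shall shrink it finitely many times. For $b\in B$ we write the fibre as $F_b=\C/\Lambda$, with origin $o=F_b\cap\Sigma$. Let $Y\subset S_0$ be the closure of the set of points of exact order two on these fibres.

\begin{lemma}\label{modular}
For a prime $\ell$, the curve of pairs $(b,\Lambda')$, with $\Lambda'\subset\Lambda$ of index $\ell$, is irreducible of geometric genus $11\ell-12$. In particular $Y$ is irreducible of geometric genus $10$, and it is a big divisor on $S_0$.
\end{lemma}

\begin{proof}
The monodromy group on $\Lambda/\ell\Lambda$ is generated by $24$ transvections. A common non-zero fixed vector would give a second section. So two of the transvections have different axes, and the group is $\mathrm{SL}_2(\mathbb F_\ell)$. The curve is therefore a connected cover of $\PP^1$ of degree $\ell+1$. Each transvection acts on the sheets as an $\ell$-cycle, so the canonical class has degree $-2(\ell+1)+24(\ell-1)$. For $\ell=2$ the curve is birational to $Y$, and adjunction gives $Y^2\geq18$.
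\end{proof}

Choose a family $(\cS,\cL)\to T$ of polarized K3 surfaces over a smooth affine curve, with fibre $(S_0,L_0)$ over $0\in T$. We ask that it pass through a very general point of $\cF_p$, and that its Kodaira--Spencer class $\theta$ at $0$ satisfy
\begin{equation}\label{ks}
\langle\theta,c_1(F)\rangle\neq0 .
\end{equation}
This is possible because the moduli stack is smooth and irreducible, with tangent space $c_1(L_0)^\perp\subset H^1(T_{S_0})$, and $F$ is not proportional to $L_0$. Shrinking $T$, we may assume that the point $0$ is the divisor of a function $t$, and that $\cH=H^0(\cS,\cL)$ is free of rank $p+1$, with $\cH/t\cH=H^0(L_0)$. We write $\PP(\cH)\to T$ for the bundle with fibres $|L_t|$.

For very general $t$ we have $\Pic S_t=\Z L_t$, so all curves in $|L_t|$ are integral. It suffices to prove the general type assertion of Theorem \ref{main} for these surfaces. Indeed, over a finite cover of a dense open subset of $\cF_p$, the components of the Severi varieties have smooth projective models in families, and their plurigenera are constant by \cite{Siu}.

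Fix $e_0,e_1\in\cH$ lifting the polynomials $1$ and $z$, and extend the coordinate $z$ to $\cS$ by $z=e_1/e_0$. For $b\in B$ let $I$ be the ideal of $F_b$ in $\cS$, and put $N=I/I^2$. There is an exact sequence
\begin{equation}\label{ext}
0\to\cO_{F_b}\cdot t\to N\to\cO_{F_b}\cdot(z-b)\to0 .
\end{equation}
Its class is the image of $\theta$ in $H^1(N_{F_b/S_0})$. The symplectic form identifies $T_{S_0}\to N_{F_b/S_0}$ with the restriction map $\Omega_{S_0}\to\omega_{F_b}$. So the class is non-zero by \eqref{ks}; compare \cite[Proposition 2.1]{Ch2}.

We identify $\cL|_{F_b}$ with $\cO(o)$ by means of $e_0$. A section of $I^j\cL$ then has a \emph{leading form} in
\[
M_j=H^0\bigl(F_b,\Sym^jN\otimes\cO(o)\bigr).
\]
Let $u\in M_1$ be the leading form of $e_1-be_0$. Since \eqref{ext} does not split, $u$ has a pole at $o$, and its polar part is a multiple of $t$. Let $\sigma,\zeta,\wp$ be the Weierstrass functions of $\Lambda$. We scale the coordinate $w$ on $\C$, and with it $\Lambda$, so that
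\[
v=u-\zeta(w)\,t
\]
is holomorphic. Then $v,t$ is a frame of the pull-back of $N$ to $\C$. Define forms $f_j$ of degree $j$ by
\begin{equation}\label{gen}
\sum_{j\geq0}f_j\frac{\lambda^j}{j!}
=e^{\lambda v}\,\frac{\sigma(w+\lambda t)}{\sigma(w)}
=\exp\Bigl(\lambda u-\sum_{i\geq2}\wp^{(i-2)}(w)\frac{(\lambda t)^i}{i!}\Bigr).
\end{equation}
The last expression shows that $f_j$ is $\Lambda$-periodic and has no term $u^{j-1}t$. The middle one shows that $f_j$ is monic in $v$, and that its coefficients in the frame $v,t$ have at most simple poles on $\Lambda$. Hence $f_j\in M_j$. The first few are
\begin{equation}\label{first}
f_0=1,\quad f_1=u,\quad f_2=u^2-\wp\,t^2,\quad f_3=u^3-3\wp\,ut^2-\wp'\,t^3 .
\end{equation}
Reduction modulo $t$ gives an exact sequence
\[
0\to M_{j-1}\xrightarrow{\ t\ }M_j\to H^0(\cO(o))=\C ,
\]
so the forms $t^{j-i}f_i$, $0\leq i\leq j$, are a basis of $M_j$.

\begin{lemma}\label{basis}
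There are sections $s_0,\dots,s_p\in\cH$ such that $s_j$ restricts to $(z-b)^j$ on $S_0$, lies in $I^j\cL$, and has leading form $f_j$. We may take $s_0=e_0$ and $s_1=e_1-be_0$. After shrinking $B$, the $s_j$ depend algebraically on $b$.
\end{lemma}

\begin{proof}
Suppose that $s_0,\dots,s_{j-1}$ have been found, and let $s$ be any lift of $(z-b)^j$. If $s$ vanishes along $F_b$ to order $i<j$, its leading form is divisible by $t$. Subtracting a combination of the $t^{i-h}s_h$ with $h<i$ raises the order and does not change $s|_{S_0}$. Eventually the order is $j$, and the leading form lies in $f_j+tM_{j-1}$. One more subtraction gives $s_j$. The forms $u$, $dw$ and $f_j$ depend algebraically on $b$, so the argument can be carried out over the function field of $B$.
\end{proof}

We can now find the limit of the condition that a curve be singular at a point. Put $U_0=\pi^{-1}(B)\setminus\Sigma$. The function $y=\wp'(w)$ is regular on $U_0$, and its divisor is $Y\cap U_0$. Choose an open set $U\subset\cS$ with special fibre $U_0$, on which $e_0\neq0$ and the relative tangent bundle has a frame $\partial_z,\partial_w$ with
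\[
\partial_z z=1,\qquad \partial_w z=0,\qquad \partial_w|_{F_b}=\partial/\partial w .
\]
For $s\in\cH$ put $G(s)=s/e_0$, a regular function on $U$.

\begin{lemma}\label{jet}
For every $s\in\cH$ the function $H(s)=t^{-2}\,\partial_wG(s)$ is regular on $U$. If $s$ restricts to $P$ on $S_0$, then
\begin{equation}\label{limit}
G(s)=P(z),\quad \partial_zG(s)=P'(z),\quad H(s)=-\tfrac12\,y\,P''(z)\qquad\text{on }U_0 .
\end{equation}
Moreover, along any fibre $F_b$ with $b\in B$ we have $H(s_0)=H(s_1)=0$ and
\begin{equation}\label{third}
\begin{gathered}
H(s_2)\equiv-\wp' \bmod I,\qquad H(s_3)\equiv-3\wp'u-\wp''t \bmod I^2,\\
H(s_j)\in I^2\quad\text{for } j\geq4 .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
The derivation $\partial_w$ kills $z-b$ and $t$, which generate $I$. So it preserves the powers of $I$, and acts on leading forms by differentiating their coefficients in the frame $u,t$. Thus $\partial_wG(s_j)$ is zero for $j\leq1$ and lies in $I^j$ for $j\geq2$.

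The $s_j$ form a basis of $\cH$ near $0\in T$. Hence $\partial_wG(s)\in I^2$ for every $s$ and every $b$. The fibres $F_b$ cover $U_0$, so $\partial_wG(s)$ is divisible by $t^2$.

Now \eqref{third} follows from \eqref{first}. Finally, $s\equiv\sum_jP^{(j)}(b)s_j/j!$ modulo $t$, which gives \eqref{limit} on $F_b$.
\end{proof}

For $t\neq0$, the curve $s=0$ is singular at a point of $U_t$ exactly when $G(s)$, $\partial_zG(s)$ and $H(s)$ vanish there.

\section{Standard cases in the proof of Theorem \ref{main}: Reduction to a system of equations}\label{s5}

We begin with the range in which the nodes are general. The statement is a familiar one in the theory of secant varieties, see \cite{CC}, and here it follows at once from Lemma \ref{jet}.

\begin{proof}[Proof of Theorem \ref{main} for $3\delta\leq p$]
At $\delta$ general points of $U_0$, the $3\delta$ functionals \eqref{limit} are non-zero multiples of $P(z_i)$, $P'(z_i)$, $P''(z_i)$. They are independent, by Hermite interpolation. So $\delta$ general double points impose independent conditions on $|L_t|$ for general $t$.

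Consider the pairs consisting of a general set of $\delta$ points and a curve singular at them. They form a Zariski locally trivial $\PP^{p-3\delta}$-bundle over an open subset of $S_t^{[\delta]}$, of total dimension $g$. For very general $t$ all the curves are integral, so the bundle maps to $|L_t|$ with finite fibres. By Lemma \ref{nodal}, its general curve is $\delta$-nodal.

The independence of the conditions and the existence of such a nodal curve are open conditions on $(S,L)$. Whenever they hold, the bundle is birational to a component of $V_\delta(S,L)$.
\end{proof}

For $3\delta>p$ we impose nodes on the curves of an auxiliary family, which we call a \emph{parameter space of type $n$}. The parameter space of type $0$ is $\cW=\PP(\cH)$. In this case $Y_0$ denotes a point, and all conditions below that involve $b$ are omitted. For $3\leq n\leq p$, a parameter space of type $n$ is a smooth $T$-scheme $\cW$, together with a $T$-morphism to $\PP(\cH)$ which on the special fibre is
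\[
\cW_0=\{(\beta,[Q])\in Y_n\times\PP^{p-n}: Q(b)\neq0\}\longrightarrow|L_0|,\qquad P=(z-b)^nQ(z).
\]
Here $Y_n$ is an irreducible curve of geometric genus at least two, \'etale over $B$, and $b$ is the image of $\beta$. We construct these spaces in Section \ref{s6}.

Fix a parameter space of type $n$, and integers $a,k\geq0$ with
\begin{equation}\label{num}
p=n+3a+2k .
\end{equation}
Put $m=a+k$. In $\cW\times_TU\times_T\dots\times_TU$, with $m$ factors $U$, write $s$ for the section given by $\cW$ and $x_1,\dots,x_m$ for the points. Restrict to the open set where the $z_i=z(x_i)$ are distinct, and remove from its special fibre the locus where some $z_i$ equals $b$. Let $\cI$ be the subscheme defined there by
\begin{equation}\label{system}
G(s)(x_i)=\partial_zG(s)(x_i)=H(s)(x_i)=0,\qquad i=1,\dots,m .
\end{equation}
The symmetric group $\mathfrak S_m$ acts freely on $\cI$.

\begin{proposition}\label{fibre}
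The special fibre of $\cI/\mathfrak S_m$ is reduced. Its components are $X_0,\dots,X_a$, where $X_j$ is birational to
\[
S_0^{[a-j]}\times\Sym^{k+j}Y\times Y_n\times\PP^j .
\]
The scheme $\cI/\mathfrak S_m$ is smooth over $T$ at their generic points. If $a\geq1$, then $D=X_0\cap X_1$ is a prime divisor of $X_0$. At its generic point the total space is smooth, and the special fibre is the normal crossing divisor $X_0+X_1$.
\end{proposition}

\begin{proof}
By \eqref{limit}, on the special fibre the first two equations in \eqref{system} say that
\[
P(z)=(z-b)^n\prod_{i=1}^m(z-z_i)^2\cdot R(z),\qquad \deg R\leq a .
\]
So they define a smooth variety, namely an open subset of $Y_n\times U_0^m\times\PP^a$. On this variety $P''(z_i)$ is a unit times $R(z_i)$, and the remaining equations become
\begin{equation}\label{toric}
y(x_i)\,R(z_i)=0,\qquad i=1,\dots,m .
\end{equation}
At any point, at most $a$ of the values $R(z_i)$ vanish, and they are independent linear forms in $R$. The function $y(x_i)$ depends only on $x_i$, and has non-zero differential where it vanishes. Hence those factors in \eqref{toric} which vanish at a given point are part of a system of local coordinates.

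It follows that $\cI_0$ is a reduced complete intersection. It has one component for each subset $J\subset\{1,\dots,m\}$ with $|J|\leq a$, given by $R(z_i)=0$ for $i\in J$ and $x_i\in Y$ for $i\notin J$. Those with $|J|=a-j$ give $X_j$. At a point lying on only one component, the $3m$ equations have independent differentials on the special fibre, so $\cI$ is smooth over $T$ there.

The intersection $D$ is the image of the irreducible locus where $R$ has the roots $z_1,\dots,z_a$, and where $x_1$ and $x_{a+1},\dots,x_m$ lie on $Y$. Fix a general point of this locus. Let $\cI'$ be defined by all the equations \eqref{system} except $H(s)(x_1)=0$. It is smooth over $T$ at our point. Let $\mathfrak m$ be the maximal ideal of the point in $\cI'$.

Apply Lemma \ref{basis} to the fixed fibre through the chosen point $x_1$. Write $s=\sum\alpha_js_j$, where the $\alpha_j$ are local functions on $\cW$. At our point $P$ has a zero of order exactly three at $z_1$, so $\alpha_2\in\mathfrak m$ and $\alpha_3\notin\mathfrak m$. Also $\wp'=0$ and $\wp''\neq0$ at $x_1$. Now \eqref{third} gives
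\[
H(s)(x_1)\equiv-\alpha_3\,\wp''\,t \mod \mathfrak m^2 .
\]
Thus $\cI$ is smooth at this point. Its special fibre is locally $y(x_1)R(z_1)=0$, which has normal crossings.
\end{proof}

Let $\cI^\circ$ be the connected component of the smooth locus of $\cI/\mathfrak S_m$ which contains the generic point of $X_0$. If $a\geq1$, it also contains the generic points of $D$ and $X_1$.

\begin{proposition}\label{gt}
Assume that $k\leq3$, and that $k\geq1$ if $a\geq1$. Let $\cX$ be a normal variety, projective over $T$. Suppose there is an \'etale $T$-morphism $\cI^\circ\to\cX$, defined near the special fibre and injective on it. Then the components of a very general fibre $\cX_t$ are of general type.
\end{proposition}

\begin{proof}
The special fibre of $\cI^\circ$ is identified with an open subset of $\cX_0$. So $X_0$ gives a component of $\cX_0$ of multiplicity one. A smooth projective model of it is
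\[
\bar X=S_0^{[a]}\times\Sym^k\bar Y\times\bar Y_n ,
\]
where $\bar Y$ and $\bar Y_n$ are the smooth projective models of $Y$ and $Y_n$. As $\bar Y$ has genus $10$, its $j$-th symmetric product is of general type for $j\leq9$. If $a=0$, then $\bar X$ is of general type and Proposition \ref{crit} applies.

Let $a\geq1$. The canonical class of $S_0^{[a]}$ is trivial, so $\bar X$ is not uniruled. We check the conditions of Proposition \ref{crit} for $X=X_0$ and $X'=X_1$. Condition (i) is part of Proposition \ref{fibre}.

The divisor $\bar D$ is the pull-back of the prime divisor on $S_0^{[a]}$ of subschemes meeting $Y$. That divisor is the preimage of $Y+\Sym^{a-1}S_0\subset\Sym^aS_0$, which is big because $Y$ is big. The class $K_{\bar X}$ is the pull-back of a big class on $\Sym^k\bar Y\times\bar Y_n$. Hence $K_{\bar X}+\eta\bar D$ is big for all $\eta>0$, which is (ii).

Finally, $X_1$ is birational to $Z\times\PP^1$, where
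\[
Z=S_0^{[a-1]}\times\Sym^{k+1}\bar Y\times\bar Y_n
\]
is not uniruled. The coordinate on $\PP^1$ is the one free root of $R$. The divisor $D$ is the locus where this root equals the $z$-coordinate of one of the $k+1$ points on $Y$. So $D$ has degree $k+1\geq2$ over $Z$, which is (iii).
\end{proof}

Put $c=3\delta-p$. Then $c+g=2\delta$, so $c$ and $g$ have the same parity.

\begin{proof}[Proof of Theorem \ref{main} for $1\leq c\leq\min(3,g)$]
Take $n=0$, $k=c$ and $a=(g-c)/2$. Then \eqref{num} holds, $m=\delta$, and $\cI^\circ$ has relative dimension $2a+k=g$. It is a locally closed subvariety of $\PP(\cH)\times_T\Sym^\delta_T\cS$. Let $\cX$ be the normalization of its closure. For very general $t$ all the curves are integral. So, by Lemma \ref{nodal}, the components of $\cX_t$ are birational to components of $V_\delta(S_t,L_t)$. They are of general type by Proposition \ref{gt}.
\end{proof}

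\section{Proof of Theorem \ref{main}: Many nodes on one fibre}\label{s6}

For large $c$ we cannot take $k=c$, since high symmetric products of $Y$ are uniruled. Instead we let $n-1$ nodes tend to a single fibre of multiplicity $n$. Throughout this section $3\leq n\leq p$.

Put $\xi=u/t$ and $\phi_j=f_j/t^j$. The $\phi_j$ are regular functions on $(F_b\setminus o)\times\A^1$, and $\phi_j$ is monic of degree $j$ in $\xi$.

Let $\Lambda'\subset\Lambda$ be a sublattice with cyclic quotient of order $n$, and let $E'=\C/\Lambda'$. Let $\chi$ be the elliptic function on $E'$ with simple poles at the points of $\Lambda/\Lambda'$, with residue $1-n$ at $0$ and residue $1$ at the others. Its trace to $F_b$ has no pole, and we fix the additive constant so that the trace is zero. Set
\[
\phi=\prod_{\lambda\in\Lambda/\Lambda'}\bigl(\xi-\chi(w+\lambda)\bigr).
\]
The $n$ translates of $\chi$ are distinct, as their residues show. So the curve $\phi=0$ is irreducible, and it is birational to $E'$ over $F_b$. In particular it determines $\Lambda'$.

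\begin{lemma}\label{block}
We have $\phi=\phi_n+\sum_{j\leq n-2}\gamma_j\phi_j$ for some constants $\gamma_j$. After shrinking $B$, the following holds for all $b$ and $\Lambda'$. The singularities of the curve $\phi=0$ are $n-1$ nodes, which lie over distinct points of $F_b\setminus o$. These nodes impose independent conditions on $\langle\phi_0,\dots,\phi_{n-2}\rangle$.
\end{lemma}

\begin{proof}
In the frame $v,t$ we have
\[
t^n\phi=\prod_\lambda\bigl(v-t(\chi(w+\lambda)-\zeta(w))\bigr).
\]
At $w=0$ only the factor with $\lambda=0$ has a pole, and it is simple. So $t^n\phi\in M_n$. This form is monic in $u$ and has no term $u^{n-1}t$, which gives the first assertion.

The discriminant of $\phi$ with respect to $\xi$ is an elliptic function on $F_b$. Its only pole is at $o$, of order at most $2n-2$. The branches of $\phi=0$ are graphs over $F_b$. So each singular point contributes at least two zeros to the discriminant, and exactly two only if it is a node. It therefore suffices to find singular points over $n-1$ distinct points of $F_b\setminus o$. This is a Zariski open condition on the irreducible modular curve of pairs $\Lambda'\subset\Lambda$ up to scaling. Since $\pi$ is not isotrivial, one example is enough.

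Take $\Lambda=\Z+\Z\tau$ and $\Lambda'=\Z+\Z n\tau$, and put
\[
\Theta_\tau(w)=\lim_{r\to\infty}\sum_{|l|\leq r}\pi\cot\pi(w+l\tau).
\]
This function has period $1$ and satisfies $\Theta_\tau(w+\tau)=\Theta_\tau(w)-2\pi i$. Hence $\chi=\Theta_\tau-n\Theta_{n\tau}$ up to a constant. As $\operatorname{Im}\tau\to\infty$ we obtain, locally uniformly in $w\notin\Z$,
\[
\chi(w+j\tau)-\chi(w)\ \longrightarrow\ n\pi\cot\pi w+\pi i(n-2j),\qquad 1\leq j\leq n-1 .
\]
The limit vanishes where $\cot\pi w=i(2j-n)/n$. These $n-1$ values are distinct and different from $\pm i$, so they are attained at $n-1$ distinct non-zero points of $\C/\Z$. By Hurwitz's theorem, any $\tau$ with large imaginary part gives the required example.

Finally, suppose that $\psi\in\langle\phi_0,\dots,\phi_{n-2}\rangle$ vanishes at the nodes. Its pull-back to $E'$ has at least $2n-2$ zeros. To count its poles, write $\psi$ as a polynomial in $v/t=\chi-\zeta$. At each of the $n-1$ non-zero points of $\Lambda/\Lambda'$ the function $v/t$ is regular, so $\psi$ has at most a simple pole. At $0$ the function $v/t$ has a simple pole, so $\phi_j$, which is monic in $v/t$, has a pole of order at most $j$. This gives at most $2n-3$ poles in all. Hence $\psi$ vanishes on the curve $\phi=0$. Its degree in $\xi$ is less than $n$, so $\psi=0$.
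\end{proof}

Let $Y_n$ be a component of the curve of pairs $(b,\Lambda')$. It is finite and \'etale over $B$. For a prime $\ell$ dividing $n$, the map $\Lambda'\mapsto\Lambda'+\ell\Lambda$ sends it onto the curve of Lemma \ref{modular}. So its geometric genus is at least $10$.

We now construct the parameter space. Over $T\times B\times\A^{n-1}\times\A^{p-n}$, with coordinates $b$, $\gamma_j$, $\rho_j$ on the last three factors, consider the section
\[
s=\sum_{j=0}^{n-2}\gamma_j\,t^{n-j}s_j+s_n+\sum_{j=n+1}^p\rho_j\,s_j ,
\]
where the $s_j$ belong to the fibre $F_b$. On $S_0$ it restricts to $(z-b)^nQ(z)$, where $Q$ is an arbitrary polynomial of degree at most $p-n$ with $Q(b)=1$.

Consider also the chart
\[
\widetilde U=\{(x,b,\xi)\in U\times B\times\A^1: z(x)-b=t\xi\}
\]
of the blow-ups of the fibres $F_b$. It is smooth over $T\times B$. Its fibres are $U_t$ for $t\neq0$, and $(F_b\setminus o)\times\A^1$ for $t=0$. By Lemma \ref{basis}, the function $t^{-n}G(s)$ is regular on this chart, and at $t=0$ it equals $\phi_n+\sum\gamma_j\phi_j$.

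Form the scheme of parameters $(t,b,\gamma,\rho)$ together with an unordered set of $n-1$ distinct singular points $q_1,\dots,q_{n-1}$ of the curve $t^{-n}G(s)=0$ in the fibre of $\widetilde U$. It is defined by $3(n-1)$ equations. At the points supplied by Lemma \ref{block}, their Jacobian with respect to the $q_i$ and $\gamma_j$ is block triangular. Its diagonal blocks are the Hessians at the nodes and the matrix $(\phi_j(q_i))$, all of which are invertible.

So the scheme is \'etale over $T\times B\times\A^{p-n}$ at these points, and $Y_n\times\A^{p-n}$ is open in its special fibre. A suitable open neighbourhood $\cW$ of $Y_n\times\A^{p-n}$ is therefore a parameter space of type $n$. For $t\neq0$ its curves have $n-1$ nodes $q_i$.

\begin{proof}[Proof of Theorem \ref{main} for $c>\min(3,g)$]
Put
\[
k=\begin{cases}0&\text{if }g=1,\\ 1&\text{if $g$ is even},\\ 2&\text{if $g\geq3$ is odd},\end{cases}
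\qquad a=\frac{g-1-k}{2},\qquad n=\frac{c-k+3}{2}.
\]
Since $c\equiv g \bmod 2$, we have $c\geq3$, $4$, $5$ in the three cases respectively. So $a\geq0$ and $n\geq3$ are integers, and $k\geq1$ if $a\geq1$. From $2\delta=g+c$ and $2p=3g+c$ we get
\[
p=n+3a+2k,\qquad \delta=(n-1)+a+k,\qquad g=2a+k+1 .
\]
Form $\cI^\circ$ from the parameter space $\cW$ just constructed. It has relative dimension $g$. There is a morphism
\[
\Phi:\cI^\circ\to\PP(\cH)\times_T\Sym^\delta_T\cS,\qquad
\Phi=\bigl([s],\ x_1+\dots+x_m+q_1+\dots+q_{n-1}\bigr).
\]
On the special fibre the $\delta$ points are distinct, by Lemma \ref{block}. There $\Phi$ determines $b$, because $F_b$ is the only fibre containing more than one of the points. It then determines the unordered $x_i$ and the polynomial $R$, and all of these are regular functions of the image. Since $Y_n\to B$ is \'etale, $\Phi$ is unramified along the special fibre. We shrink $\cI^\circ$ around this fibre so that $\Phi$ is unramified and the $\delta$ points are distinct everywhere.

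Let $\cX$ be the normalization of the closure of the image of $\Phi$. By Lemma \ref{nodal}, the components of a very general fibre $\cX_t$ are birational to components of $V_\delta(S_t,L_t)$. The induced map $\cI^\circ\to\cX$ is dominant and unramified, with normal target, so it is \'etale. By Proposition \ref{gt}, it remains to show that it is injective on the special fibre.

Suppose that two points of the special fibre have the same image in $\cX$. We have seen that they can differ only in the sublattice $\Lambda'$. As the map is \'etale, there are arcs through the two points, not contained in the special fibre, with the same image in $\cX$. Along these arcs the curves $s=0$ agree. So do the sets $\{q_i\}$, since they consist of those marked points which tend to $F_b$.

Let $b_1,b_2$ be the parameter $b$ along the two arcs, and let $\xi_1=(z-b_1)/t$ and $\xi_2=(z-b_2)/t$ be the corresponding coordinates. Both have finite limits at $q_1$. Hence the difference $\xi_1-\xi_2=(b_2-b_1)/t$ has a finite limit. The two limit curves $\phi=0$ therefore differ by a translation in $\xi$. They define the same cover of $F_b$, and so the same $\Lambda'$. This proves injectivity, and completes the proof of Theorem \ref{main}.
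\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[AC]{AC} E. Arbarello, M. Cornalba, \emph{Footnotes to a paper of Beniamino Segre}, Math. Ann. 256 (1981), 341--362.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem[BLC]{BLC} A. Bruno, M. Lelli-Chiesa, \emph{Irreducibility of Severi varieties on K3 surfaces}, arXiv:2112.09398.

\bibitem[BL]{BL} J. Bryan, N. C. Leung, \emph{The enumerative geometry of K3 surfaces and modular forms}, J. Amer. Math. Soc. 13 (2000), 371--410.

\bibitem[CGY]{CGY} N. Chen, F. Greer, R. Yang, \emph{Nodal elliptic curves on K3 surfaces}, arXiv:2001.05104.

\bibitem[Ch1]{Ch1} X. Chen, \emph{Rational curves on K3 surfaces}, J. Algebraic Geom. 8 (1999), 245--278.

\bibitem[Ch2]{Ch2} X. Chen, \emph{A simple proof that rational curves on K3 are nodal}, Math. Ann. 324 (2002), 71--104.

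\bibitem[CC]{CC} L. Chiantini, C. Ciliberto, \emph{Weakly defective varieties}, Trans. Amer. Math. Soc. 354 (2002), 151--178.

\bibitem[CD]{CD} C. Ciliberto, T. Dedieu, \emph{On the irreducibility of Severi varieties on K3 surfaces}, Proc. Amer. Math. Soc. 147 (2019), 4233--4244.

\bibitem[DS]{DS} T. Dedieu, E. Sernesi, \emph{Equigeneric and equisingular families of curves on surfaces}, Publ. Mat. 61 (2017), 175--212.

\bibitem[DP]{DP} E. D'Hoker, D. H. Phong, \emph{Calogero--Moser systems in $SU(N)$ Seiberg--Witten theory}, Nuclear Phys. B 513 (1998), 405--444.

\bibitem[EH]{EH} D. Eisenbud, J. Harris, \emph{The Kodaira dimension of the moduli space of curves of genus $\geq23$}, Invent. Math. 90 (1987), 359--387.

\bibitem[Fa]{Fa} G. Farkas, \emph{Non-abelian Brill--Noether divisors and the Kodaira dimension of $\overline{\mathcal M}_{19}$ and $\overline{\mathcal M}_{20}$}, arXiv:2612.45211.

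\bibitem[FV]{FV} G. Farkas, A. Verra, \emph{The moduli space of curves of genus 16 is uniruled}, arXiv:2610.12364.

\bibitem[GHS]{GHS} V. Gritsenko, K. Hulek, G. K. Sankaran, \emph{The Kodaira dimension of the moduli of K3 surfaces}, Invent. Math. 169 (2007), 519--567.

\bibitem[HMX]{HMX} C. Hacon, J. McKernan, C. Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. 177 (2013), 1077--1111.

\bibitem[HM]{HM} J. Harris, D. Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. 67 (1982), 23--88.

\bibitem[Ka]{Ka} Y. Kawamata, \emph{On the length of an extremal rational curve}, Invent. Math. 105 (1991), 609--611.

\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Kr]{Kr} I. M. Krichever, \emph{Elliptic solutions of the Kadomtsev--Petviashvili equation and integrable systems of particles}, Funct. Anal. Appl. 14 (1980), 282--290.

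\bibitem[Sch]{Sch} I. Schwarz, \emph{On the Kodaira dimension of the moduli space of nodal curves}, arXiv preprint, November 2018.

\bibitem[Siu]{Siu} Y.-T. Siu, \emph{Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type}, in: Complex geometry (G\"ottingen, 2000), Springer, 2002, 223--277.

\bibitem[Ta]{Ta} S. Takayama, \emph{On the invariance and lower semi-continuity of plurigenera of algebraic varieties}, J. Algebraic Geom. 16 (2007), 1--18.

\bibitem[TV]{TV} A. Treibich, J.-L. Verdier, \emph{Solitons elliptiques}, in: The Grothendieck Festschrift, Vol. III, Birkh\"auser, 1990, 437--480.

\bibitem[Vi]{Vi} E. Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. 1 (1983), 329--353.

\bibitem[Zh]{Zh} Q. Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. 590 (2006), 131--142.

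\end{thebibliography}

\end{document}
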